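\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\newtheorem{sit}[thm]{}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\bk}{\bar\kappa}
\newcommand{\bp}{\bar p}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\lto}{\longrightarrow}

\title[Semicontinuity of logarithmic plurigenera]
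{Logarithmic forms at infinity and semicontinuity of logarithmic
plurigenera}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{{\it 2020 Mathematics Subject Classification}:
14D06, 14B05, 14F17, 14R10, 14R20.\\
\mbox{\hspace{11pt}}{\it Key words}: logarithmic plurigenus, logarithmic
Kodaira dimension, affine morphism, extension of pluricanonical forms,
isolated singularity, $\C_+$-action}


\begin{document}

\begin{abstract}
We prove that the logarithmic plurigenera, summed over the components of a
fibre, are lower semicontinuous for every flat affine morphism, and more
generally for every flat morphism that is proper over an affine one. Nothing
is assumed about the singularities of the fibres or their behaviour at
infinity. For polynomials this confirms a conjecture of Zaidenberg from 1995.
We also show that all $L^2$-plurigenera of a normal isolated singular point
vanish if it lies on an affine variety with a non-trivial $\C_+$-action. This
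answers a question of Flenner and Zaidenberg. Both results rest on a
splitting of pluricanonical forms into a part that is logarithmic at infinity
and a part that is locally integrable.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $Y$ be a smooth projective variety and $D+E$ a reduced divisor on $Y$
with simple normal crossings (an SNC divisor). We think of $D$ as lying at
infinity. Among the $m$-canonical forms that are regular outside $D+E$ there
are two distinguished kinds: those that are logarithmic in a neighbourhood of
$D$, and those that have poles of order less than $m$ along $E$, i.e.\ are
locally $L^{2/m}$ on $Y\setminus D$. Our basic result is the following:
{\em if $D$ is the support of an effective semiample divisor, then a form is
a sum of forms of these two kinds as soon as it is such a sum locally at the
points of $D\cap E$}; see \ref{split}. For a quasihomogeneous variety with an
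isolated singular vertex this is the decomposition into degrees $\le 0$ and
$>0$, by \cite[2.10, 2.14]{FlZa1}.

The principal application concerns the logarithmic plurigenera $\bp_m$ and
the logarithmic Kodaira dimension $\bk$ in families of open varieties. In his
survey of exotic algebraic structures on $\C^n$, Zaidenberg
\cite[Conj.~3.6]{Za1} conjectured that $\bk$ is lower semicontinuous on the
fibres of a primitive polynomial $f:\C^n\to\C$. That is, the
desingularization of any component of a special fibre should have $\bk$ at
most that of the general fibre. He observed that this holds for $n=2$. We
prove: {\em if $f:X\to C$ is a non-constant affine morphism from a variety to
a smooth curve and $Z_1,\dots,Z_k$ are the components of any fibre, then the
general fibre $X_t$ satisfies}
$$
\bp_m(Z_1)+\dots+\bp_m(Z_k)\le \bp_m(X_t)\qquad\mbox{\em for all }m\ge 1\,.
$$
It is enough that $f$ be proper over an affine morphism, and for flat $f$ the
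base can be arbitrary; see \ref{curve}, \ref{lsc} and \ref{poly}.

For projective $f$ this inequality is a theorem of Takayama \cite{Ta}, which
completed work of Siu \cite{Si}, Kawamata \cite{Ka} and Nakayama \cite{Na}.
Invariance theorems for logarithmic plurigenera, such as those in
\cite{HMX} and the recent preprints \cite{LiWa, HuLi}, deal with proper
families of pairs in which the boundary of the special fibre deforms to the
nearby fibres. For a polynomial this need not happen. The boundary of $Z_i$
may be cut out, in part, by divisors at infinity that lie entirely in the
special fibre of a compactification. Such divisors do destroy the inequality
for quasi-affine $f$, see \ref{quasiaffine}.

A second application concerns the plurigenera $\delta_m(V,p)$ of a normal
isolated singularity, introduced by Watanabe \cite{Wa}. Flenner and
Zaidenberg asked whether they all vanish if $V$ admits a non-trivial
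$\C_+$-action, and whether $(V,p)$ is then even a quotient singularity
\cite[Problem~6]{Za2}. For affine $V$ the vanishing was known if $\dim V=2$
\cite{Mi}, if $V$ is quasihomogeneous, and for $m=1$ if $(V,p)$ is
Cohen--Macaulay \cite[Sect.~1]{FlZa2}. We show that {\em it holds for every
affine $V$}; see \ref{cplus}. In particular $(V,p)$ is log terminal if it is
$\Q$-Gorenstein. Simple examples show that the vanishing fails for projective
$V$, which the wording in \cite{Za2} allows, and that $(V,p)$ need not be a
quotient singularity; see \ref{examples}. The two applications combine into a
sharp bound for the plurigenera of the critical points on a fibre of a
polynomial, see \ref{curve}~(b) and \ref{sharp}.

The splitting is obtained from Koll\'ar's injectivity theorem by using the
given form itself, raised to the power $(m-1)/m$, as a weight, and iterating.
This device is known from the proof of the $L^{2/m}$ extension theorem of
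Berndtsson and P\u aun \cite{BePa}. Here it serves to lower the order of the
poles at infinity.

Section 1 contains the splitting theorem and an extension theorem for
logarithmic forms that follows from it. Isolated singularities are treated in
Section 2, and families in Section 3.

All schemes are separated and of finite type over $\C$, varieties are reduced
and irreducible, and points are closed points.

\section{Forms that are logarithmic at infinity}

\subsection{Logarithmic orders and admissible forms}

\begin{nota}\label{setup}
Let $Y$ be a smooth projective variety of dimension $n$, and let $D$, $E$ be
reduced divisors on $Y$ without common components such that $B:=D+E$ is an
SNC divisor. We assume that
\begin{equation}\label{semiample}
D=\Supp H\quad\mbox{for some effective semiample divisor }H\,.
\end{equation}
The case $H=0$ is allowed. We put $X:=Y\setminus D$ and call $(Y,D)$ a
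{\em good completion} of $X$. The sum of those components of $E$ that meet
$D$ is denoted by $E_\infty$.
\end{nota}

\begin{rem}\label{completion}
A smooth variety $X$ has a good completion if and only if it admits a
projective morphism to some $\C^N$. Indeed, given such a morphism, choose a
smooth projective completion $Y$ with SNC boundary on which it extends to a
morphism $Y\to\PP^N$. By properness $X$ is the full preimage of $\C^N$, and
we can take for $H$ the pullback of the hyperplane at infinity. Conversely, a
free multiple of $H$ defines a morphism $Y\to \PP^N$ under which $D$ is the
preimage of a hyperplane. Note also that (\ref{semiample}) is preserved under
pulling back by any morphism whose image is not contained in $D$.
\end{rem}

\begin{sit}\label{order}
Throughout, $m\ge 1$ is an integer and $\theta:=(m-1)/m$. By a {\em form} we
mean a rational section $\eta$ of $\omega_Y^{\otimes m}$. If $Y'\to Y$ is a
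birational morphism from a smooth variety and $F$ is a prime divisor on $Y'$,
we regard $\eta$ as a form on $Y'$ and let
$$
w_F(\eta):=\ord_F(\eta)+m\,,\qquad w_F(0):=\infty\,.
$$
At a general point of $F$ the form $\eta$ is regular if $w_F(\eta)\ge m$,
locally $L^{2/m}$ if $w_F(\eta)>0$, and logarithmic if $w_F(\eta)\ge0$. In
the last case it has a Poincar\'e residue $\res_F\eta$. This is a rational
$m$-canonical form on $F$, and it vanishes exactly when $w_F(\eta)>0$.

We will use repeatedly that logarithmic forms pull back to logarithmic forms
\cite[\S 11.1]{Ii}: if $\psi:Y'\to Y''$ is a dominant morphism of smooth
varieties of equal dimension and $B'$, $B''$ are SNC divisors with
$\psi^{-1}(B'')\subseteq B'$, then $\psi^*$ maps sections of
$\cO(m(K_{Y''}+B''))$ injectively to sections of $\cO(m(K_{Y'}+B'))$.
\end{sit}

\begin{defi}\label{admissible}
Let $M$ be the space of forms that are regular on $Y\setminus B$, and let
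\begin{align*}
Q&:=\{\eta\in M: w_F(\eta)\ge 0\mbox{ for all components $F$ of }
D+E_\infty\}\,,\\
L&:=\{\eta\in M: w_F(\eta)>0\mbox{ for all components $F$ of }E\}\,.
\end{align*}
We call $\eta\in M$ {\em admissible} if for every point $y\in D\cap E$ there
is $k\ge0$ with
\begin{equation}\label{local}
\eta\in \cO_Y(m(K_Y+B))_y+\cO_Y(m(K_Y+B)-E+kD)_y\,.
\end{equation}
\end{defi}

\begin{rem}\label{obvious}
The admissible forms constitute a vector space. Every admissible form has
$w_F\ge0$ for all $F\subseteq E_\infty$. Conversely, the elements of $Q$ are
admissible, and so are the elements of $M$ with $w_F>0$ for all
$F\subseteq E_\infty$. If $D\cap E=\emptyset$ then every element of $M$ is
admissible.
\end{rem}

\subsection{The splitting theorem}

\begin{thm}\label{split}
In the situation of \ref{setup}, the space of admissible forms is equal to
$Q+L$.
\end{thm}

\begin{sit}\label{injectivity}
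The proof uses Koll\'ar's injectivity theorem \cite{Ko} in the following
version \cite[Thm.~2.8]{Ka}. {\em Let $Y'$ be a smooth projective variety and
$\Lambda$ a semiample $\Q$-divisor whose fractional part has SNC support. Let
$\Gamma$ be an effective divisor such that, for some $k>0$, the divisor
$k\Lambda-\Gamma$ is integral and linearly equivalent to an effective
divisor. Then the natural maps
$$
H^i(Y',\cO(K_{Y'}+\lceil\Lambda\rceil))\lto
H^i(Y',\cO(K_{Y'}+\lceil\Lambda\rceil+\Gamma))
$$
are injective.}
\end{sit}

The next lemma splits a form into two summands. The first has better poles
along $D$ and the second has better poles along $E$.

\begin{lem}\label{step}
For every admissible form $\eta\neq0$ there is a form $\zeta\in M$ such that
\begin{enumerate}
\item[(i)] $w_F(\zeta)\ge\theta\, w_F(\eta)$ for all components $F$ of $D$;
\item[(ii)] $w_F(\eta-\zeta)>\theta\, w_F(\eta)$ for all components $F$ of
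$E$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a birational morphism $\sigma:Y'\to Y$ from a smooth projective
variety and an SNC divisor $T$ on $Y'$ that contains $\sigma^{-1}(B)$ and the
support of the divisor $\Div(\eta)$ of $\eta$ on $Y'$. Call a prime divisor
$F$ on $Y'$ {\em infinite} if $\sigma(F)\subseteq D$, and {\em finite}
otherwise. By (\ref{semiample}) the infinite divisors are exactly the
components of $\sigma^*H$. Consider the subdivisors
$$
N:=\sum_{F\ {\rm finite},\ w_F(\eta)\le0}F
\qquad\mbox{and}\qquad
P:=\sum_{F\ {\rm infinite},\ w_F(\eta)<0}F
$$
of $T$.

We claim that $N\cap P=\emptyset$. Suppose that a component $F$ of $N$ meets
a component $G$ of $P$, and choose a point $x\in F\cap G$ on no other
component of $T$. As $\eta$ is regular on $Y\setminus B$ and has a pole along
$F$, we have $\sigma(F)\subseteq B$, and so $\sigma(F)\subseteq E$. Hence
$y:=\sigma(x)$ lies in $D\cap E$. If $d$ and $e$ are local equations of $D$
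and $E$ at $y$, then by (\ref{local})
$$
\eta=\eta_1+e\,d^{-k}\eta_2\qquad\mbox{with}\quad
\eta_1,\eta_2\in\cO_Y(m(K_Y+B))_y\,.
$$
Let $z_1,\dots,z_n$ be local coordinates at $x$ with $F=\{z_1=0\}$ and
$G=\{z_2=0\}$, and let
$$
\Omega:=\Bigl(\frac{dz_1}{z_1}\wedge\frac{dz_2}{z_2}\wedge dz_3\wedge\dots
\wedge dz_n\Bigr)^{\otimes m}.
$$
Near $x$ we have $\eta=u\,z_1^az_2^b\,\Omega$ with a unit $u$ and with
$a=w_F(\eta)\le0$, $b=w_G(\eta)<0$. By \ref{order}, $\eta_1$ and $\eta_2$ are
regular multiples of $\Omega$. Moreover $\sigma^*e$ is divisible by $z_1$,
whereas $\sigma^*d$ is a unit times a power of $z_2$, because $F$ is finite.
Thus
$$
u\,z_1^az_2^b=g+z_1z_2^{-l}h\qquad\mbox{for some }g,h\in\cO_{Y',x}\,,\
l\ge0\,.
$$
The right hand side has no pole along $F$, whence $a=0$. Restricting to $F$
we find that $z_2^b|_F$ is regular at $x$. This contradicts $b<0$ and proves
the claim.

For a prime divisor $F$ on $Y'$ we now let
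$$
c_F:=\left\{\begin{array}{ll}
\lceil\theta\, w_F(\eta)\rceil&\mbox{if $F$ is infinite,}\\[2pt]
\lfloor\theta\, w_F(\eta)\rfloor+1&\mbox{if $F$ is finite.}
\end{array}\right.
$$
If $F\not\subseteq T$ then $w_F(\eta)=m$ and $c_F=m$. Therefore
$$
\cF:=\omega_{Y'}^{\otimes m}\Bigl(\sum_F(m-c_F)F\Bigr)
$$
is an invertible sheaf. Its sections over an open set $U$ are the forms that
satisfy $w_F\ge c_F$ for all $F$ meeting $U$. We have $w_F(\eta)\ge c_F$ if
$F$ is infinite and $w_F(\eta)\ge0$, and also if $F$ is finite and
$w_F(\eta)>0$. Hence
$$
\eta\in H^0(Y'\setminus(N\cup P),\cF)\,.
$$

For a small rational number $\varepsilon>0$ consider the $\Q$-divisor
$$
\Lambda:=(m-1)K_{Y'}-\theta\Div(\eta)+\varepsilon\,\sigma^*H\
\sim_\Q\ \varepsilon\,\sigma^*H\,.
$$
It is semiample, and its fractional part is supported in $T$. If $h_F$ is the
coefficient of $F$ in $\sigma^*H$, then
$$
\lceil-\theta\ord_F(\eta)+\varepsilon h_F\rceil
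=m-1-\lfloor\theta\, w_F(\eta)-\varepsilon h_F\rfloor=m-c_F\,,
$$
and so $\cF\cong\cO(K_{Y'}+\lceil\Lambda\rceil)$. Since
$P\subseteq\Supp\sigma^*H$, we can apply \ref{injectivity} with $\Gamma=jP$
for every $j\ge0$. It follows that the restriction map
\begin{equation}\label{restriction}
H^1(Y',\cF)\lto\varinjlim_j H^1(Y',\cF(jP))=H^1(Y'\setminus P,\cF)
\end{equation}
is injective.

By the claim, the open sets $Y'\setminus N$ and $Y'\setminus P$ cover $Y'$.
In their Mayer--Vietoris sequence the coboundary of $\eta$ lies in the kernel
of (\ref{restriction}), so it vanishes. Thus there is a form $\zeta$ with
$$
\zeta\in H^0(Y'\setminus N,\cF)\qquad\mbox{and}\qquad
\eta-\zeta\in H^0(Y'\setminus P,\cF)\,.
$$
No infinite divisor lies in $N$, and no finite divisor lies in $P$. This
gives (i) and (ii). Finally, let $F$ be the proper transform of a prime
divisor on $Y$ that is not contained in $B$. Then $F$ is finite and
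$w_F(\eta)\ge m$, so that $F\not\subseteq N$ and $w_F(\zeta)\ge c_F\ge m$.
Hence $\zeta\in M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{split}]
By \ref{obvious} the elements of $Q+L$ are admissible. For integers
$a,b\ge0$ let $A(a,b)$ be the space of admissible forms with $w_F\ge-a$ for
all $F\subseteq E$ and $w_F\ge-b$ for all $F\subseteq D$. We show that
$A(a,b)\subseteq Q+L$ by induction on $a+b$.

By \ref{obvious} we have $A(a,0)\subseteq Q$. So let $b>0$ and
$0\ne\eta\in A(a,b)$. Take $\zeta$ as in \ref{step} and put
$\xi:=\eta-\zeta$. For $F\subseteq E_\infty$ we have $w_F(\eta)\ge0$, and so
$w_F(\xi)>0$ by (ii). Hence $\xi$ is admissible, and then so is $\zeta$.
Moreover
$$
w_F(\zeta)\ge-\theta b>-b\quad(F\subseteq D)\qquad\mbox{and}\qquad
w_F(\xi)>-\theta a\ge-a\quad(F\subseteq E)\,.
$$
As $\zeta+\xi=\eta$, we also get $w_F(\xi)\ge-b$ for $F\subseteq D$ and
$w_F(\zeta)\ge-a$ for $F\subseteq E$. Thus $\zeta\in A(a,b-1)$. If $a=0$ then
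$\xi\in L$, and if $a>0$ then $\xi\in A(a-1,b)$. In both cases
$\eta\in Q+L$ by induction.
\end{proof}

\subsection{Extending logarithmic forms from a hypersurface}

The splitting theorem allows us to remove the superfluous poles at infinity
of a form without changing its residue.

\begin{cor}\label{residue}
In the situation of \ref{setup}, let $\bar S$ be a component of $E$, and
assume that the other components of $E$ do not meet $D$. Let $\eta\in M$ be a
form with $w_{\bar S}(\eta)\ge0$ whose residue $\rho:=\res_{\bar S}\eta$ has
at most logarithmic poles along $D\cap\bar S$. Then there is a form
$\alpha\in Q$ with $w_{\bar S}(\alpha)\ge0$ and $\res_{\bar S}\alpha=\rho$.
\end{cor}

\begin{proof}
Near a point $y\in D\cap E$ we have $B=D+\bar S$, and $\rho$ is a section of
the restriction of $\cO_Y(m(K_Y+B))$ to $\bar S$. Lift it to
$\eta_1\in\cO_Y(m(K_Y+B))_y$. Then $w_{\bar S}(\eta-\eta_1)>0$, so that
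(\ref{local}) holds. By \ref{split} we can write $\eta=\alpha+\beta$ with
$\alpha\in Q$ and $\beta\in L$, and $\res_{\bar S}\beta=0$.
\end{proof}

\begin{sit}\label{known}
To produce a first extension $\eta$, with no control at infinity, we use two
known results. Let $\pi:W\to V$ be a projective morphism from a smooth
variety onto an affine variety, and let $S\subseteq W$ be a smooth prime
divisor. Then {\em the restriction map
$$
H^0(W,\cO(m(K_W+S)))\lto H^0(S,\cO(mK_S))
$$
is surjective for all $m\ge1$ in each of the following cases.}
\begin{enumerate}
\item[(a)] (Kawamata \cite[Thm.~A]{Ka}) {\em $\pi$ is birational and is an
isomorphism at a general point of $S$.}
\item[(b)] (Takayama \cite{Ta}; see also \cite[Thm.~1.6]{GuPi}) {\em $V$ is a
smooth curve and $S$ is a component of a fibre of $\pi$.}
\end{enumerate}
The hypothesis in \cite{Ka} is that a multiple of $K_W+S$ be linearly
equivalent to the sum of a $\pi$-ample divisor and an effective divisor not
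containing $S$. In case (a) this is automatic.
\end{sit}

\begin{lem}\label{first}
Let $X$ be a smooth variety that is projective over an affine variety. Let
$S\subseteq X$ be a smooth prime divisor on which some regular function
$g\neq0$ vanishes. Then the residue map
$$
H^0(X,\cO(m(K_X+S)))\lto H^0(S,\cO(mK_S))
$$
is surjective.
\end{lem}

\begin{proof}
Choose a good completion $(Y,D)$ of $X$ on which $g$ extends to a morphism
$Y\to\PP^1$ and the closure $\bar S$ of $S$ is smooth. We may assume that $H$
is base point free. The preimage $Y^\circ\supseteq X$ of $\C$ is projective
over $\C$, and $\bar S$ is a component of its fibre over $0$. If $H=0$ then
\ref{known}~(b) applies directly, so let $H\ne0$.

A section $\rho$ of $\cO(mK_S)$ extends to a section of
$\cO(m(K_{\bar S}+lH|_{\bar S}))$ for some $l>0$. Let $\tau:\tilde Y\to Y$ be
the double cover associated with $\cO(lH)$ and a general member of $|2lH|$.
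By Bertini's theorem $\tilde Y$ is a smooth variety and
$\tilde S:=\tau^*\bar S$ is a smooth divisor, possibly with two disjoint
components. We have
$$
K_{\tilde Y}+\tilde S\sim\tau^*(K_Y+\bar S+lH)\,.
$$
Applying \ref{known}~(b) to each component of $\tilde S$ and adding the
results, we extend $\tau^*\rho$ to a section of
$\tau^*\cO(m(K_Y+\bar S+lH))$ over $\tau^{-1}(Y^\circ)$. Its average under
the covering involution descends to a section of $\cO(m(K_Y+\bar S+lH))$ over
$Y^\circ$ that extends $\rho$. It remains to restrict this section to $X$.
\end{proof}

\begin{thm}\label{extension}
Let $(Y,D)$ be a good completion of $X$, and let $\bar S\not\subseteq D$ be a
prime divisor such that $D+\bar S$ is an SNC divisor. If some regular
function $g\ne0$ on $X$ vanishes on $\bar S\cap X$, then the residue map
$$
H^0(Y,\cO(m(K_Y+D+\bar S)))\lto
H^0(\bar S,\cO(m(K_{\bar S}+D|_{\bar S})))
$$
is surjective for all $m\ge1$.
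\end{thm}

\begin{proof}
By \ref{completion} and \ref{first}, a form in the space on the right is the
residue of a section of $\cO(m(K_Y+\bar S))$ over $X$. Now apply
\ref{residue} with $E=\bar S$.
\end{proof}

\begin{sit}\label{plurigenera}
If $U$ is a smooth variety and $\bar U$ is a smooth completion with SNC
boundary $\Delta$, then $\bp_m(U):=h^0(\bar U,\cO(m(K_{\bar U}+\Delta)))$
\cite{Ii}. For a singular variety $\bp_m$ is by definition that of a
resolution. These numbers are invariant under proper birational morphisms. By
\ref{order},
\begin{equation}\label{monotone}
\bp_m(V)\le\bp_m(V')\quad\mbox{if $V'\to V$ is a dominant morphism and }
\dim V'=\dim V\,.
\end{equation}
For a scheme $Z$ with reduced irreducible components $Z_1,\dots,Z_k$ we let
$$
\bp_m(Z):=\sum_i\bp_m(Z_i)\qquad\mbox{and}\qquad\bk(Z):=\max_i\bk(Z_i)\,.
$$
Thus $\bk(Z)$ is the order of growth of $\bp_m(Z)$ in $m$, and is $-\infty$
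if all these numbers vanish.
\end{sit}

\begin{cor}\label{deletion}
For every reduced divisor $Z$ on a smooth affine variety $V$ we have
$$
\bp_m(V\setminus Z)\ge\bp_m(V)+\bp_m(Z)\,.
$$
\end{cor}

\begin{proof}
Choose a projective birational morphism $X\to V$ that is an isomorphism over
$V\setminus Z$, and a good completion $(Y,D)$ of $X$, in such a way that $D$
and the closures $\bar S_i$ of the proper transforms of the components of $Z$
form an SNC divisor. By (\ref{monotone}) the space
$H^0(Y,\cO(m(K_Y+D+\sum\bar S_i)))$ has dimension at most
$\bp_m(V\setminus Z)$. Consider on it the map $(\res_{\bar S_i})_i$. The
kernel has dimension at least $\bp_m(V)$, and by \ref{extension} the image
has dimension at least $\bp_m(Z)$.
\end{proof}

\section{Isolated singularities of affine varieties}

\subsection{A global description of the plurigenera}

\begin{nota}\label{singular}
Let $V$ be an affine variety of dimension $n\ge2$ and $\Sigma$ a finite set
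of normal isolated singular points of $V$. Away from $\Sigma$ the
singularities of $V$ are arbitrary. Let $\pi:X\to V$ be a projective
resolution that is an isomorphism over a punctured neighbourhood of $\Sigma$
and for which $E:=\pi^{-1}(\Sigma)_{\rm red}$ is an SNC divisor. Let $(Y,D)$
be a good completion of $X$. As $E$ is complete, it does not meet $D$.

We write $Q_m(V,\Sigma)$ for the space $Q$ of \ref{admissible}. It consists
of the $m$-canonical forms that are regular on $X\setminus E$ and logarithmic
along $D$, with no condition along $E$.

For $p\in\Sigma$ the {\em $m$-th $L^2$-plurigenus} is
$$
\delta_m(V,p):=\dim_\C\,\omega^{[m]}_{V,p}/\cL_p\,,\qquad\mbox{where}\quad
\cL:=\pi_*\cO_X(mK_X+(m-1)E)
$$
and $\omega_V^{[m]}=\cO_V(mK_V)$ near $p$. It does not depend on $\pi$, and a
$\Q$-Gorenstein singularity $(V,p)$ is log terminal if and only if
$\delta_m(V,p)=0$ for all $m$; see \cite{Wa} and \cite[Sect.~1]{FlZa1}.
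\end{nota}

\begin{thm}\label{global}
With the notation of \ref{singular} there is an exact sequence
$$
0\to H^0(Y,\cO(m(K_Y+D)+(m-1)E))\to Q_m(V,\Sigma)\to
\bigoplus_{p\in\Sigma}\omega^{[m]}_{V,p}/\cL_p\to0\,.
$$
In particular,
$$
\dim Q_m(V,\Sigma)\ge\bp_m(V)+\sum_{p\in\Sigma}\delta_m(V,p)\,.
$$
\end{thm}

\begin{proof}
Let $\cM$ be the direct image on $V$ of $\omega_{X\setminus E}^{\otimes m}$.
This quasicoherent sheaf coincides with $\cL$ outside $\Sigma$ and with
$\omega_V^{[m]}$ near $\Sigma$. In the notation of \ref{admissible} we have
$M=H^0(V,\cM)$ and $L=H^0(V,\cL)$. Since $V$ is affine,
$$
M/L\cong H^0(V,\cM/\cL)=\bigoplus_{p\in\Sigma}\omega^{[m]}_{V,p}/\cL_p\,.
$$
By \ref{obvious} and \ref{split} we have $M=Q+L$. Hence $Q$ surjects onto
$M/L$. The kernel $Q\cap L$ is the first term of the sequence, and it
contains $H^0(Y,\cO(m(K_Y+D)))$.
\end{proof}

\subsection{Polynomial curves and $\C_+$-actions}

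\begin{thm}\label{lines}
Let $p$ be a normal isolated singular point of an affine variety $V$ of
dimension $n$. Assume that there is a dominant morphism
$T\times\C\to V\setminus\{p\}$, where $T$ is a variety of dimension $n-1$.
Then $\delta_m(V,p)=0$ for all $m\ge1$.
\end{thm}

\begin{proof}
By \ref{global} it suffices to show that $Q_m(V,\{p\})=0$. This is done by a
standard argument, cf.\ \cite[Prop.~1.10]{FlZa2}. We may assume that $T$ is
smooth. The induced rational map $\psi$ from $T\times\PP^1$ to $Y$ is defined
outside a subset of codimension $2$. This subset does not dominate $T$, so
after shrinking $T$ the map $\psi$ is a morphism. As $\pi$ is proper, $\psi$
maps $T\times\C$ into $X\setminus E$. For general $t\in T$ the curve
$\{t\}\times\C\to V$ is not constant and so does not extend to a morphism
$\PP^1\to V$. Therefore $F:=T\times\{\infty\}$ is mapped into $D$.

Thus $\psi$ takes values in $Y\setminus E$, and $\psi^{-1}(D)=F$. By
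\ref{order}, pulling back embeds $Q_m(V,\{p\})$ into the space of sections of
$\cO(m(K_{T\times\PP^1}+F))$. This sheaf has degree $-m$ on the curves
$\{t\}\times\PP^1$, so it has no non-zero sections.
\end{proof}

\begin{cor}\label{cplus}
Let $V$ be an affine variety with a non-trivial $\C_+$-action, and let
$p\in V$ be a normal isolated singular point. Then $\delta_m(V,p)=0$ for all
$m\ge1$. If $(V,p)$ is $\Q$-Gorenstein then it is log terminal, and hence
Cohen--Macaulay and rational.
\end{cor}

\begin{proof}
The connected group $\C_+$ preserves the singular locus and so fixes $p$. Let
$\partial\ne0$ be the associated locally nilpotent derivation, and choose a
regular function $s$ with $h:=\partial s\ne0$ and $\partial h=0$. The action
then gives an isomorphism of $T\times\C$ onto the open set $\{h\ne0\}$, where
$T:=\{s=0,\ h\neq0\}$. This open set contains no fixed point, so \ref{lines}
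applies. The remaining assertions follow from \ref{singular} and
\cite[Thm.~5.22]{KoMo}.
\end{proof}

\begin{exa}\label{examples}
(1) In \ref{cplus} one cannot replace `affine' by `quasiprojective'. The cone
$\{x^4+y^4+z^4=0\}\subseteq\PP^3$ carries the $\C_+$-action
$(x:y:z:u)\mapsto(x:y:z:u+tx)$, whereas its vertex has $\delta_1=4$.

(2) The singularity need not be a quotient singularity if $\dim V\ge3$. The
quadric $\{xy=zu\}\subseteq\C^4$ admits the locally nilpotent derivation
$u\partial_y+x\partial_z$, and the local class group of its vertex is
infinite.

(3) Without the $\Q$-Gorenstein assumption the singularity need not be
rational. Let $\Gamma$ be a smooth projective curve of positive genus. The
normal affine cone over $\PP^1\times\Gamma$, for any polarization, carries an
action of $\C_+\subseteq{\rm SL}_2(\C)$. It is not Cohen--Macaulay, because
$H^1(\PP^1\times\Gamma,\cO)\ne0$.
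\end{exa}

\section{Logarithmic plurigenera in families}

\subsection{Families over a curve}

\begin{defi}
A morphism $f:X\to S$ is called {\em semi-affine} if it is the composition of
a proper morphism $X\to V$ and an affine morphism $V\to S$ (cf.\
\cite{GoLa}). We write $X_s$ for its fibre over a point $s\in S$.
\end{defi}

Affine morphisms and proper morphisms are semi-affine. The property is
preserved by base change and by restriction to closed subschemes of $X$.
Recall from \ref{plurigenera} that $\bp_m(X_s)$ is a sum over the components
of $X_s$.

\begin{thm}\label{curve}
Let $f:X\to C$ be a non-constant semi-affine morphism from a variety to a
smooth curve. Fix a point $0\in C$ and $m\ge1$. Then for general $t\in C$ the
following hold.
\begin{enumerate}
\item[(a)] $\bp_m(X_0)\le\bp_m(X_t)$.
\item[(b)] If $X$ is smooth and affine of dimension $\ge3$ and
$\Sigma\subseteq X_0$ is a set of isolated critical points of $f$, then
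$$
\bp_m(X_0)+\sum_{p\in\Sigma}\delta_m(X_0,p)\le\bp_m(X_t)\,.
$$
\end{enumerate}
\end{thm}

\begin{proof}
We may assume that $C$ is affine, so that $X$ is proper over an affine
variety. Let $\bar C$ be the smooth completion of $C$. By Chow's lemma,
resolution of singularities and \ref{completion} we can find a proper
birational morphism $\pi:X'\to X$ from a smooth variety and a good completion
$(Y,D)$ of $X'$ with the following properties: $f\circ\pi$ extends to a
morphism $\bar f:Y\to\bar C$, and $D\cup\bar f^{-1}(0)$ is an SNC divisor.

For general $t$ the fibre $Y_t$ is smooth, $D|_{Y_t}$ is an SNC divisor, and
$X'_t$ is the disjoint union of resolutions of the components of $X_t$. Hence
\begin{equation}\label{rank}
\bp_m(X_t)={\rm rank}\,\bar f_*\cO_Y(m(K_Y+D))\,.
\end{equation}
The components $Z_1,\dots,Z_k$ of $X_0$ have codimension $1$ in $X$. As $\pi$
is surjective, each $Z_i$ is dominated by a component $S_i$ of $X'_0$. Let
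$\bar S_i$ be its closure in $Y$. Note that $S_i$ lies in the zero set of a
non-zero regular function pulled back from $C$.

(a) Let $R_i:=H^0(\bar S_i,\cO(m(K_{\bar S_i}+D|_{\bar S_i})))$. By
(\ref{monotone}) we have $\dim R_i=\bp_m(S_i)\ge\bp_m(Z_i)$. Choose a basis
$(\rho_{ij})_j$ of $R_i$. By \ref{extension} there are forms $\alpha_{ij}$ on
$Y$ such that
\begin{enumerate}
\item[(i)] $\alpha_{ij}$ is a section of $\cO_Y(m(K_Y+D))$ outside
$\bar f^{-1}(0)$;
\item[(ii)] $w_{\bar S_i}(\alpha_{ij})\ge0$ and
$\res_{\bar S_i}\alpha_{ij}=\rho_{ij}$;
\item[(iii)] $\alpha_{ij}$ has no pole along $\bar S_l$ for $l\ne i$.
\end{enumerate}
These forms are linearly independent over the function field $\C(C)$. Indeed,
suppose that $\sum_{i,j}c_{ij}\alpha_{ij}=0$ is a non-trivial relation.
Multiplying by a power of a local parameter, we may assume that all $c_{ij}$
are regular at $0$ and that not all of them vanish there. Taking the residue
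along $\bar S_i$ gives $\sum_jc_{ij}(0)\rho_{ij}=0$ for every $i$, a
contradiction. In view of (i) and (\ref{rank}) it follows that
\begin{equation}\label{count}
\sum_i\dim R_i\le\bp_m(X_t)\,,
\end{equation}
proving (a).

(b) At a point $p\in\Sigma$ the fibre $X_0$ has an isolated hypersurface
singularity of dimension $\ge2$. So it is normal at $p$, and $p$ lies on
exactly one component $Z_i$. We can choose $\pi$ to be an isomorphism outside
the singular locus of $(X_0)_{\rm red}$. Then $S_i$ is the proper transform
of $Z_i$. With $\Sigma_i:=\Sigma\cap Z_i$, the preimage
$G_i:=\pi^{-1}(\Sigma_i)_{\rm red}$ is a divisor in $X'_0$ that does not meet
$D$. The resolution $S_i\to Z_i$ and the completion
$(\bar S_i,D|_{\bar S_i})$ are as in \ref{singular}. This time we let
$R_i:=Q_m(Z_i,\Sigma_i)$, so that by \ref{global}
$$
\dim R_i\ge\bp_m(Z_i)+\sum_{p\in\Sigma_i}\delta_m(X_0,p)\,.
$$
It suffices to lift a basis $(\rho_{ij})_j$ of $R_i$ to forms with the
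properties (i)--(iii), since (\ref{count}) then follows as before.

Let $\pi^\circ$ be the restriction of $\pi$ to $X'\setminus G_i$, and
consider the residue map
\begin{equation}\label{sheaves}
\pi^\circ_*\,\cO_{X'\setminus G_i}(m(K_{X'}+S_i))\lto
\pi^\circ_*\,\cO_{S_i\setminus G_i}(mK_{S_i})
\end{equation}
of quasicoherent sheaves on $X$. Outside $\Sigma_i$ it is surjective by
\ref{known}~(a). Near a point $p\in\Sigma_i$ the map $\pi^\circ$ is the
inclusion of the complement of $p$. As $X$ and $Z_i$ are normal of dimension
$\ge2$ at $p$, the map (\ref{sheaves}) is there the adjunction map
$\omega_X(Z_i)^{\otimes m}\to\omega_{Z_i}^{\otimes m}$, which is surjective
as well. Since $X$ is affine, (\ref{sheaves}) is surjective on global
sections.

Thus $\rho_{ij}$ is the residue of a form that is logarithmic along
$\bar S_i$ and regular outside $D+\bar S_i+G_i$. Applying \ref{residue} with
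$E=\bar S_i+G_i$ gives a form $\alpha_{ij}$ satisfying (i)--(iii).
\end{proof}

\begin{rem}
If $f$ is affine, we may first normalize $X$, using (\ref{monotone}). Then
$\pi$ is an isomorphism at a general point of $S_i$, and \ref{known}~(a) can
be used in place of \ref{first}. So the affine case, like all of Section~2,
does not depend on the analytic result \ref{known}~(b).
\end{rem}

\begin{exa}\label{quasiaffine}
(1) The theorem fails for quasi-affine morphisms, even smooth ones. Let $X$
be $\C^2$ with the points $(0,0)$ and $(0,1)$ removed, and let $f(t,x)=t$.
Then $\bk(X_0)=1$, whereas $X_t\cong\C$ for $t\ne0$.

(2) For smooth affine morphisms the inequality may be strict. On the surface
$X=\{(tx-1)(tx-2)\ne0\}\subseteq\C^2$ the same function has $X_0\cong\C$ and
$\bk(X_t)=1$ for $t\ne0$.
\end{exa}

\subsection{Families over an arbitrary base}

\begin{thm}\label{lsc}
Let $f:X\to S$ be a flat semi-affine morphism of schemes. Then $S$ is a
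finite union of locally closed subsets on each of which all the functions
$$
s\longmapsto\bp_m(X_s)\quad(m\ge1)\qquad\mbox{and}\qquad
s\longmapsto\bk(X_s)
$$
are constant. Moreover, these functions are lower semicontinuous in the
Zariski topology.
\end{thm}

\begin{proof}
Suppose first that $S=C$ is a smooth curve. By flatness the reduced
irreducible components $X^1,\dots,X^l$ of $X$ dominate $C$. Every component
of a fibre $X_0$ is a component of some $X^j_0$. For general $t$ the
components of $X^1_t,\dots,X^l_t$ are exactly those of $X_t$, each occurring
once. Adding the inequalities \ref{curve}~(a) for the $X^j$ we obtain
\begin{equation}\label{special}
\bp_m(X_0)\le\bp_m(X_t)\qquad\mbox{for general }t\in C\,.
\end{equation}
For arbitrary $S$ this applies to the pullback of $f$ to any smooth curve.

For the first assertion it suffices, by Noetherian induction, to assume that
$S$ is a variety and to find a dense open subset on which all $\bp_m(X_s)$
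are constant. For this purpose we may replace $S$ by a dense open subset of a
finite cover. Applying resolution of singularities to the components of the
geometric generic fibre, we may therefore assume the following. The variety
$S$ is smooth, and there are smooth projective morphisms $Y^j\to S$ with
relative SNC divisors $D^j$ such that, for every $s\in S$, the varieties
$Y^j_s\setminus D^j_s$ are resolutions of the distinct components of $X_s$.
Then for each $m$ the function
$$
\bp_m(X_s)=\sum_jh^0(Y^j_s,\cO(m(K_{Y^j_s}+D^j_s)))
$$
is upper semicontinuous, and so it takes its minimum on a dense open subset
$U_m$. Any point of $S$ lies on an irreducible curve that meets $U_m$, unless
$S$ is a point. Applying (\ref{special}) to the normalization of this curve
shows that $U_m=S$. This proves the first assertion.

We may assume that the subsets $S'$ in the resulting decomposition of $S$ are
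irreducible. If $s\notin S'$ is a point in the closure of $S'$, choose an
irreducible curve through $s$ whose general point lies in $S'$. By
(\ref{special}) we have $\bp_m(X_s)\le\bp_m(X_{s'})$ for all $s'\in S'$ and
all $m$, and consequently $\bk(X_s)\le\bk(X_{s'})$. Hence the sublevel sets
of all our functions are closed.
\end{proof}

In particular, in \ref{curve} the set of general points $t$ can be chosen
independently of $m$.

\begin{cor}\label{open}
Let $f:X\to S$ be a flat semi-affine morphism with fibres of pure dimension
$n$. Then the set of points $s\in S$ for which $X_s$ has a component of log
general type is open, and the set of points with $\bk(X_s)=-\infty$ is
closed.
\end{cor}

\subsection{Fibres of polynomials}

Part (a) of the next corollary contains Zaidenberg's conjecture
\cite[3.6]{Za1}.

\begin{cor}\label{poly}
Let $f\in\C[x_1,\dots,x_n]$ be a polynomial with irreducible general fibre
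$F$, and let $Z_1,\dots,Z_k$ be the components of an arbitrary fibre $Z$.
\begin{enumerate}
\item[(a)] We have $\sum_i\bp_m(Z_i)\le\bp_m(F)$ for all $m\ge1$, and so
$\bk(Z_i)\le\bk(F)$ for all $i$.
\item[(b)] If $\bk(F)=0$ then $\bk(Z_i)=-\infty$ for all $i$ with at most one
exception.
\item[(c)] Let $n\ge3$ and let $p\in Z$ be an isolated critical point of $f$.
If $(Z,p)$ is not log terminal then $\bk(F)\ge0$. If it is not log canonical
then $F$ is of log general type.
\end{enumerate}
\end{cor}

\begin{proof}
(a) is a special case of \ref{lsc}. If $\bk(F)=0$ then $\bp_m(F)\le1$ for all
$m$, whereas a component with $\bk(Z_i)\ge0$ has $\bp_m(Z_i)\ge1$ for all
sufficiently divisible $m$. Thus (b) follows from (a).

By \ref{curve}~(b) we have $\delta_m(Z,p)\le\bp_m(F)$, which gives the first
assertion of (c). For the second, let $\omega$ generate $\omega_{Z,p}$. If
$(Z,p)$ is not log canonical then $\omega$ has a pole of order $\ge2$ along
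some exceptional divisor $G$ over $p$, on a resolution as in \ref{singular}.
Hence $g\,\omega^{\otimes m}\in\cL_p$ implies $\ord_G(g)>m$. By Izumi's
theorem \cite{Iz, Re} there is a constant $c>0$ such that $\ord_G$ is at most
$c$ times the $\fm$-adic order on the normal local ring $(\cO_{Z,p},\fm)$.
Therefore
$$
\delta_m(Z,p)\ge\dim_\C\cO_{Z,p}/\fm^{\lfloor m/c\rfloor}\,,
$$
and the right hand side grows like $m^{n-1}$.
\end{proof}

\begin{exa}\label{sharp}
The inequality \ref{curve}~(b) is sharp for every $m$ and in every dimension.
Let $f$ be homogeneous of degree $d$ in $n\ge3$ variables with an isolated
critical point at the origin, and let $A:=\C[x_1,\dots,x_n]/(f)$. By
\cite[2.22, 2.23]{FlZa1} the zero fibre $Z$ has
$$
\delta_m(Z,0)=\dim A_{\le m(d-n)}\,.
$$
The general fibre $F$ is completed by the smooth hypersurface
$\{f=x_0^d\}\subseteq\PP^n$ with smooth boundary $\{x_0=0\}$. The log
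canonical sheaf of this completion is $\cO(d-n)$, and its homogeneous
coordinate ring modulo the non-zero divisor $x_0$ is $A$. Hence also
$\bp_m(F)=\dim A_{\le m(d-n)}$.
\end{exa}

Zaidenberg posed his conjecture in connection with tom Dieck's hyperbolic
modification. An {\em exotic $\C^n$} is a smooth affine variety that is
diffeomorphic to $\R^{2n}$ but not isomorphic to $\C^n$.

\begin{cor}\label{exotic}
Let $f\in\C[x_1,\dots,x_n]$, $n\ge3$, be an irreducible polynomial with
$f(0)=0$ whose zero fibre $Z$ is smooth and contractible with $\bk(Z)\ge0$.
Then every fibre of the polynomial $\tilde f(x,z):=f(zx)/z$ on $\C^{n+1}$ is
an exotic $\C^n$ of logarithmic Kodaira dimension at least $\bk(Z)$.
\end{cor}

\begin{proof}
By \cite[3.3, 3.5]{Za1} all fibres of $\tilde f$ are smooth and diffeomorphic
to $\R^{2n}$, the non-zero fibres are mutually isomorphic, and
$\bk(\tilde f^{-1}(0))\ge\bk(Z)$. By \ref{poly}~(a) the same bound holds for
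the non-zero fibres. Since $\bk(\C^n)=-\infty$, no fibre is isomorphic to
$\C^n$.
\end{proof}

\end{document}
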